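\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{op}[thm]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Morse theory of geodesics in infinite dimensions]{Morse theory of geodesics on infinite-dimensional Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a smooth variational principle for minimax values, and we use it to develop a Morse theory of geodesics with generic endpoint on an arbitrary complete Riemannian Hilbert manifold. No Palais-Smale, Fredholm or curvature condition is assumed. It follows that two generic points are joined by at least as many geodesics as the total Betti number of the loop space, and that Serre's theorem on infinitely many geodesics holds generically in infinite dimensions.
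\end{abstract}

\maketitle

\section{Introduction}

This paper has two purposes. The main one is to count the geodesics which join two points of a complete infinite-dimensional Riemannian manifold, in the way that Morse and Serre did in finite dimensions. The other is to provide the tool which makes this possible, namely a smooth variational principle that applies to saddle points as well as to minima. We begin with some background.

On a complete finite-dimensional manifold the Hopf-Rinow theorem gives one geodesic between any two points, and Morse theory gives many more. For almost every pair of points, the space of paths joining them has the homotopy type of a CW complex with one cell for each geodesic \cite{Mi}, and there are infinitely many geodesics unless the manifold is contractible \cite{Se}. In infinite dimensions even the first step fails. Grossman \cite{Gr} found a complete manifold with two points that no minimal geodesic joins, and in Atkin's example \cite{At} no geodesic joins them at all. Ekeland \cite{Ek} showed with his variational principle that such pairs are rare: the points which can be reached from a given one by a unique minimal geodesic form a residual set.

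Perturbed minimization has since become the usual substitute for compactness. Azagra, Ferrera and L\'opez-Mesas \cite{AFL} carried the smooth variational principle of Deville, Godefroy and Zizler \cite{DGZ} over to Riemannian manifolds, under a hypothesis later removed in \cite{AFLR, JS}. They applied it to Hamilton-Jacobi equations, and they combined it with Ekeland's theorem to identify the distance to a boundary as the viscosity solution of $\|du\|=1$. These methods, however, only detect minimizers. The geodesics of positive index, which give the other branches of the multivalued solution of that equation, are out of their reach.

The Morse theory of Palais and Smale \cite{Pa1} does not apply either. The energy need not satisfy the Palais-Smale condition, Sard's theorem is false \cite{Ku}, and conjugate points may fill a whole interval of a geodesic \cite{BEPT}. The results we know of restore compactness by an additional hypothesis, or by changing the metric. Terng \cite{Te} treats distance functions on proper Fredholm submanifolds of Hilbert space. Bauer and Maier \cite{BM} find periodic geodesics by minimax on half-Lie groups, assuming a Palais-Smale condition modulo translations. Maier \cite{Ma} obtains minimal geodesics after a conformal deformation. We refer to \cite{BiM} for a survey of the geometry of Hilbert manifolds.

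We will show that, for a generic endpoint, completeness is enough. Let $N$ be a nonempty closed submanifold of $M$; the main case is that of a single point. Let $\Omega=\Omega(N,q)$ be the space of $H^1$ paths from $N$ to $q$, let $E$ be the energy, and put $\Omega^b=\{E<b\}$, so that $\Omega^\infty=\Omega$. The critical points of $E$ are the geodesics which leave $N$ orthogonally. We call one of them \emph{regular} if the Hessian of $E$ there is invertible and has finite index. Given $b$ and a field of coefficients, write
$$
m_j=\#\{\text{regular geodesics of index $j$ in }\Omega^b\},\qquad \beta_j=\dim H_j(\Omega^b),
$$
both regarded as elements of $\{0,1,\dots,\infty\}$.

\begin{thm}\label{main}
Let $M$ be a complete connected Riemannian manifold, modelled on any Hilbert space, and let $N$ be a nonempty closed submanifold. For all $q$ in a residual subset of $M$, the following hold for every $b\in(0,\infty]$, every $k\geq 0$ and every field.
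\begin{enumerate}
\item $m_0+\dots+m_k\geq\beta_0+\dots+\beta_k$.
\item Suppose that each $\Omega^t$, $t<b$, contains only finitely many regular geodesics of index at most $k$. Then there is a $k$-connected map to $\Omega^b$ from a CW complex of dimension at most $k$ which has exactly $m_j$ cells of each dimension $j\leq k$. If the hypothesis holds for all $k$, then $\Omega^b$ has the homotopy type of a CW complex with $m_j$ cells of each dimension $j$.
\item $m_k\geq\beta_k$, unless $q$ is $k$-exceptional.
\end{enumerate}
\end{thm}

Exceptional points are described in Definition \ref{exceptional}. There are none unless the $k$-th and $(k+1)$-th focal times are finite and equal along a whole open set of geodesics, and in that case they are limits of the corresponding multiple focal points. We do not know whether this exception is needed. It plays no role in (1), in (2), or in the following consequences.

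\begin{cor}[Serre's theorem in infinite dimensions]\label{serre}
Let $M$ be a complete connected Riemannian manifold. For $(p,q)$ in a residual subset of $M\times M$, the number of geodesics from $p$ to $q$ is at least the sum of the Betti numbers of the loop space of $M$. It is infinite unless this loop space has the homotopy type of a finite complex. In particular, it is infinite if $M$ is not contractible and is homotopy equivalent to a finite-dimensional CW complex.
\end{cor}

\begin{cor}\label{normals}
Let $N$ be any closed submanifold of a Hilbert space $H$. For $q$ in a residual subset of $H$ there are at least $\sum_j\dim H_j(N)$ points $x\in N$ such that $q-x$ is orthogonal to $T_xN$.
\end{cor}

The last statement is a counterpart, for all degrees, of Stechkin's theorem \cite{Ste} on the generic existence of nearest points.

Section 2 collects what we need about path spaces and index forms. In Section 3 we show that any minimax value becomes a critical value, with the expected bounds on the Morse index, after an arbitrarily small smooth perturbation. The perturbation is a series, as in the principle of Borwein and Preiss \cite{BP}, but its coefficients are chosen at random, and compactness comes from applying Struwe's monotonicity trick \cite{St} to all of them at once.

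In Section 4 we perturb the energy by a function of the position of the path at a single instant close to the final one. This produces true geodesics whose endpoints tend to $q$, and after a slight change they are regular. Finally, in Section 5, Baire's theorem allows us to pass from geodesics ending near $q$ to geodesics ending at $q$, and we prove the results stated above.

\section{Preliminaries and tools}

Our Riemannian manifolds are $C^\infty$, metrizable and modelled on Hilbert spaces, separable or not, and the metric induces the topology of each tangent space. Completeness is metric completeness, and it implies that geodesics are defined for all times \cite{La}. A closed submanifold is an embedded submanifold without boundary which is closed as a subset. Homology is singular, with coefficients in a field. For a real function $f$ we write $f^t=\{f<t\}$.

We call a chart \emph{tame} if its range is bounded and convex, the metric is uniformly equivalent to the Hilbert norm on it, and the Christoffel map $\mathcal C$ and its derivative are bounded. Any chart becomes tame when restricted to a small ball. In a tame chart the curvature is bounded, and a function has bounded first and second derivatives if and only if its gradient and its covariant Hessian are bounded.

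\medskip
\noindent{\bf Indices}

Let $Q$ be a bounded quadratic form on a Hilbert space. Its index $\ind Q$ is the supremum of the dimensions of the subspaces on which $Q$ is negative definite. We denote by $\ind^*Q$ the infimum of the codimensions of the closed subspaces on which $Q$ is coercive, that is, $Q(v)\geq\kappa|v|^2$ for some $\kappa>0$. Both take values in $\{0,1,\dots,\infty\}$, and $\ind Q\leq\ind^*Q$. For finite $k$, the conditions $\ind Q\geq k$ and $\ind^*Q\leq k$ are open in the norm topology.

The equality $\ind Q=\ind^*Q<\infty$ holds exactly when $Q$ has finite index and is represented by an invertible operator. Indeed, if it holds, the space is the direct sum of a finite-dimensional negative subspace and a coercive one. For $v=v_-+v_+$ the associated bilinear form then satisfies $Q(v,v_+-v_-)=Q(v_+)-Q(v_-)$, so the operator is bounded below. The converse follows from the spectral theorem.

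\medskip
\noindent{\bf The space of paths}

Let $M$, $N$ be as in Theorem \ref{main}, and let $\Omega$ be the set of $H^1$ paths $\gamma:[0,1]\to M$ with $\gamma(0)\in N$ and $\gamma(1)=q$. Since the image of a path is covered by finitely many tame charts, the usual construction \cite[Chapter 2]{Kl} makes $\Omega$ a smooth Hilbert manifold, weakly homotopy equivalent to the corresponding space of continuous paths. The energy $E(\gamma)=\frac12\int_0^1|\gamma'|^2$ is smooth. The tangent space $T_\gamma\Omega$ consists of the $H^1$ fields $V$ along $\gamma$ with $V(0)\in T_{\gamma(0)}N$ and $V(1)=0$. Writing $\nabla V$ for the covariant derivative along $\gamma$, we use the metric
$$
\|V\|^2=\int_0^1|\nabla V|^2,\qquad\text{and we have}\qquad dE(\gamma)V=\int_0^1\langle\gamma',\nabla V\rangle .
$$
Thus $\sqrt{2E}$ and the evaluation maps $\gamma\mapsto\gamma(t)$ are $1$-Lipschitz.

The manifold $\Omega$ is complete. Indeed, along a curve of finite length in $\Omega$ the paths have bounded energy and converge uniformly. In finitely many tame charts covering the limit, the coordinate $H^1$ norm of a field along these paths is at most a constant times $\|\cdot\|$, so the convergence holds in $H^1$.

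Let $\nu N$ be the normal bundle of $N$, and put $\gamma_v(t)=\exp(tv)$ for $v\in\nu N$. The critical points of $E$ are the paths $\gamma_v|_{[0,1]}$ with $\exp v=q$. The energy of such a path is $|v|^2/2$, and the Hessian there is the index form
$$
I_v(V)=\int_0^1\big(|\nabla V|^2-\langle R(V,\gamma_v')\gamma_v',V\rangle\big)\,dt-\langle A_vV(0),V(0)\rangle ,
$$
where $A_v$ is the shape operator of $N$. For any $v\in\nu N$ we set $i(v)=\ind I_v$ and $i^*(v)=\ind^*I_v$, and we call $v$ \emph{regular} if $i(v)=i^*(v)<\infty$. In parallel frames $I_v$ depends continuously on $v$, so the sets $\{i\geq k\}$ and $\{i^*\leq k\}$ are open.

The spaces $\Omega(N,q)$ are the fibers of a submersion onto $M$, the endpoint map. By the implicit function theorem, \emph{regular vectors persist}: if $v$ is regular, then for $q'$ near $\exp v$ there is a regular vector $v(q')$ of the same index, depending continuously on $q'$, with $\exp v(q')=q'$ and $v(\exp v)=v$. When $N$ is a point, the same is true if both endpoints vary.

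The next lemma will replace Sard's theorem. A much finer analysis of conjugate points can be found in \cite{BEPT}.

\begin{lem}\label{shorten}
If $v\in\nu N$ and $0<s<1$, then $i^*(sv)\leq i(v)$. Consequently $s\mapsto i(sv)$ is nondecreasing and, if $i(v)<\infty$, then $sv$ is regular of index $i(v)$ for all $s<1$ close to $1$.
\end{lem}

\begin{proof}
We may assume that $j=i(v)$ is finite. Write $I=I_v$, and use parallel translation to regard fields as functions with values in a fixed Hilbert space, and the curvature term as a bounded family of operators $R(t)$. Take a $j$-dimensional subspace on which $I$ is negative definite, and let $\mathcal W$ be its $I$-orthogonal complement. Then $\mathcal W$ has codimension $j$, and $I\geq0$ on $\mathcal W$. The restriction of $I$ to the fields vanishing on $[s,1]$ is a rescaling of $I_{sv}$. So it suffices to prove that $I$ is coercive on the space of those $V\in\mathcal W$ which vanish on $[s,1]$.

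Otherwise there are such fields $V_n$ with $\|V_n\|=1$ and $I(V_n)\to0$. By the Cauchy-Schwarz inequality, $I(V_n,\cdot)\to0$ in norm on $\mathcal W$, and hence on the whole space. Testing with fields that vanish at both ends, we find constant vectors $\xi_n$ such that
$$
V_n'(t)-\int_t^1R\,V_n-\xi_n\longrightarrow0\quad\text{in }L^2[0,1].
$$
On $[s,1]$ the first two terms vanish, so $\xi_n\to0$. Since $V_n(1)=0$, Gronwall's inequality gives $V_n'\to0$ in $L^2$, a contradiction. The last assertion follows because $\{i\geq j\}$ is open.
\end{proof}

The \emph{focal times} of $v$ are $t_0(v)=0$ and $t_k(v)=\inf\{s>0: i(sv)\geq k\}\in(0,\infty]$ for $k\geq1$. By the lemma,
\begin{equation}\label{between}
sv\text{ is regular of index $k$ whenever }t_k(v)<s<t_{k+1}(v).
\end{equation}

\begin{defn}\label{exceptional}
Let $\mathcal Z_k$ be the set of all $v\in\nu N$ such that $t_k(v)=1$ and $t_k=t_{k+1}$ on a neighborhood of $v$. A point $q$ is \emph{$k$-exceptional} if $q=\lim\exp v_n$ for some $v_n\in\mathcal Z_k$ with $\sup|v_n|<\infty$.
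\end{defn}

\section{A smooth variational principle for minimax values}

Let $f$ be a continuous function on a Riemannian manifold $X$. Let $\Gamma$ be a nonempty family of continuous maps $\sigma:D\to X$, whose domains are nonempty compact polyhedra that may depend on $\sigma$. For any continuous function $G$ on $X$ put
$$
c(G)=\inf_{\sigma\in\Gamma}\max G\circ\sigma .
$$

\begin{defn}\label{class}
We say that $\Gamma$ is a \emph{minimax class} for $f$ if there are $a\in\R$ and $b\leq\infty$, with $a<c(f)<b$, such that $\Gamma$ is stable under the homotopies $\sigma_s$ which take values in $f^b$ and are stationary on $\sigma_0^{-1}(f^a)$. It has \emph{dimension at most $k$} if all the domains do. It is \emph{homological of degree $k$} if, for some nonzero $\alpha\in H_k(f^b,f^a)$, it consists of all maps $\sigma:D\to f^b$ with $\dim D\leq k$ and $\alpha\in\sigma_*H_k(D,\sigma^{-1}(f^a))$.
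\end{defn}

The usual mountain pass and finite-dimensional linking classes are of this kind, with $b=\infty$.

\begin{thm}[Smooth minimax principle]\label{principle}
Let $X$ be a complete connected Riemannian manifold, let $\Gamma$ be a minimax class for $f\in C^1(X)$, and let $\delta>0$.
\begin{enumerate}
\item There is $\varphi\in C^1(X)$, with $\|\varphi\|_\infty<\delta$ and $\|d\varphi\|_\infty<\delta$, such that $G=f+\varphi$ has a critical point $x$ with $G(x)=c(G)$.
\item If $X$ is a Hilbert space, $f\in C^2(X)$ and $r\geq2$, one can take $\varphi\in C^r(X)$ with all derivatives of order at most $r$ bounded by $\delta$. One can also require that $\ind d^2G(x)\leq k$ if $\Gamma$ has dimension at most $k$, and that $\ind d^2G(x)\leq k\leq\ind^*d^2G(x)$ if $\Gamma$ is homological of degree $k$.
\end{enumerate}
\end{thm}

Index bounds of this type are classical when the Palais-Smale condition holds and the Hessians are Fredholm \cite{LS}. Approximate versions, for Palais-Smale sequences of functions with H\"older continuous second derivative, are proved in \cite{FG, BCJS}.

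We divide the proof into three lemmas. They are stated in greater generality than the theorem requires, because in Section 4 the perturbation will only be allowed to depend on a part $e(x)$ of the variable.

Let $Z$ be a complete metric space, and let $Y$ be a Banach space of bounded continuous functions on $Z$, with $\|\cdot\|_Y\geq\|\cdot\|_\infty$. We say that $Y$ \emph{confines compact sets} if for each $\eps\in(0,1]$ there is $\theta\in(0,1]$ with the following property. For every compact $K\subset Z$ and every $\eta>0$ there is $\psi\in Y$ such that $\psi\geq0$, $\|\psi\|_Y\leq1$, $\psi\leq\eta$ on $K$, and $\{\psi\leq\theta\}$ is covered by finitely many balls of radius $\eps$.

\begin{lem}\label{confine}
The following spaces confine compact sets: the bounded $C^1$ functions with bounded derivative on a complete connected Riemannian manifold, and the space $C^r_b(H)$ of $C^r$ functions on a Hilbert space $H$ whose derivatives of order $0,\dots,r$ are bounded. In both cases the norm is the largest of the supremum norms involved.
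\end{lem}

\begin{proof}
The first space is complete by \cite[Section 3]{AFL}. By \cite{JS} (or \cite{AFLR} in the separable case), every Lipschitz function on a Riemannian manifold is a uniform limit of $C^1$ functions whose Lipschitz constants exceed its own by as little as we wish. Hence, for $h=\frac12\min\{d(\cdot,K),1\}$, there is a $1$-Lipschitz $C^1$ function $\psi$ with $h\leq\psi\leq h+\min\{\eta,\frac12\}$. We can take $\theta=\eps/4$.

For the second space, fix a smooth nondecreasing function $\vartheta$ with $\vartheta(t)=t$ on $[0,1]$ which is constant on $[2,\infty)$. Let $P$ be an orthogonal projection with finite-dimensional kernel, let $\rho\geq1$, and put
$$
\psi(x)=A^{-1}\big(\vartheta(|Px|^2)+\vartheta(|x|^2/\rho^2)\big).
$$
Then $\|\psi\|_Y\leq1$ for a constant $A\geq2$ depending only on $r$. A suitable choice of $P$ and $\rho$ gives $\psi\leq\eta$ on $K$. If $\psi(x)\leq\theta:=\eps^2/(4A)$, then $|Px|\leq\eps/2$ and $|x|\leq\rho$, and the set of such points is covered by finitely many $\eps$-balls.
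\end{proof}

The next lemma is the main step. It says that, after a perturbation, the parts of a minimizing sequence which lie at or above the minimax level project into a single compact set.

\begin{lem}\label{tight}
Suppose that $Y$ confines compact sets, that $e:X\to Z$ is continuous, and that $c(f)$ is finite. For every $\delta>0$ there are $\varphi\in Y$ with $\|\varphi\|_Y<\delta$ and maps $\sigma_n\in\Gamma$ such that, setting $G=f+\varphi\circ e$ and
\begin{equation}\label{top}
T=\{G\geq c(G)\}\cap\bigcup_n\operatorname{Im}\sigma_n,
\end{equation}
we have $\max G\circ\sigma_n\to c(G)$, and $e(T)$ is relatively compact.
\end{lem}

\begin{proof}
Let $\theta_n$ correspond to the radius $1/n$, and put $\eta_n=8^{-n}\theta_n$, $\eps_1=\delta/2$, $\eps_{n+1}=\eta_n\eps_n/2$. Then $\sum_n\eps_n<\delta$ and $\sum_{m>n}\eps_m\leq\eta_n\eps_n$.

We choose functions $\psi_n\in Y$ inductively. Given $\psi_1,\dots,\psi_{n-1}$, the functions
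$$
g=f+\sum_{m<n}\lambda_m\,\psi_m\circ e,\qquad0\leq\lambda_m\leq\eps_m,
$$
form a compact family for the uniform distance. So there is a finite set $\Gamma_n\subset\Gamma$ such that for each such $g$ some $\sigma\in\Gamma_n$ satisfies $\max g\circ\sigma\leq c(g)+\eta_n\eps_n$. Take $\psi_n\geq0$ with $\|\psi_n\|_Y\leq1$, such that $\psi_n\leq\eta_n$ on the compact set $\bigcup_{\sigma\in\Gamma_n}e(\operatorname{Im}\sigma)$ and $\{\psi_n\leq\theta_n\}$ is covered by finitely many balls of radius $1/n$.

For $\lambda\in\Lambda=\prod_n[0,\eps_n]$ put $\varphi_\lambda=\sum_n\lambda_n\psi_n$ and $\hat c(\lambda)=c(f+\varphi_\lambda\circ e)$. The function $\hat c$ is nondecreasing in each variable, and $|\hat c(\lambda)-\hat c(\mu)|\leq\sum_n|\lambda_n-\mu_n|$. Write $\lambda=(\lambda',\lambda_n,\lambda'')$. Testing with a suitable member of $\Gamma_n$ we get
$$
\hat c(\lambda',\eps_n,\lambda'')\leq\hat c(\lambda',0,0)+\eta_n\eps_n+\eps_n\eta_n+\sum_{m>n}\eps_m\leq\hat c(\lambda',0,\lambda'')+3\eta_n\eps_n .
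$$
Give $\Lambda$ the product of the normalized Lebesgue measures. Integrating first in $\lambda_n$, we see that the mean of $\partial_n\hat c\geq0$ is at most $3\eta_n$. Therefore
$$
\int_\Lambda\sum_n\frac{\partial_n\hat c}{\theta_n}\leq3\sum_n8^{-n}<1 .
$$
By the theorems of Rademacher and Fubini, at almost every $\lambda$ the function $\hat c$ is differentiable with respect to $(\lambda_1,\dots,\lambda_n)$ for every $n$. Fix such a $\lambda$, with $0<\lambda_n<\eps_n$ for all $n$ and $\sum_n\partial_n\hat c(\lambda)/\theta_n<1$, and let $\varphi=\varphi_\lambda$.

Put $\Psi_n=\sum_{m\leq n}\psi_m/\theta_m$. The derivative of $s\mapsto c(G+s\Psi_n\circ e)$ at $0$ is less than $1$. Hence there are $s_n\in(0,1/n)$ and $\sigma_n\in\Gamma$ such that
$$
G+s_n\Psi_n\circ e<c(G)+s_n\quad\text{on }\operatorname{Im}\sigma_n .
$$
This gives $\max G\circ\sigma_n\to c(G)$. It also shows that $\Psi_n<1$ on the compact set $K_n=e(\{G\geq c(G)\}\cap\operatorname{Im}\sigma_n)$, so that $K_n\subset\{\psi_m\leq\theta_m\}$ whenever $n\geq m$. Thus $e(T)=\bigcup_nK_n$ is totally bounded.
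\end{proof}

We now extract a critical point. The second step of the proof below adapts the general position argument of \cite{LS}, and the first one is modelled on the bump method of Andreotti and Grauert \cite{AG}. With $a,b$ as in Definition \ref{class}, put
$$
\delta_0=\tfrac13\min\{1,\ c(f)-a,\ b-c(f)\}.
$$

\begin{lem}\label{extract}
Let $X$ be complete, let $\Gamma$ be a minimax class for $f$, and let $G\in C^1(X)$ satisfy $\|G-f\|_\infty<\delta_0$. Let $\sigma_n\in\Gamma$ satisfy $\max G\circ\sigma_n\to c:=c(G)$, and define $T$ by \eqref{top}. Assume that every sequence $(x_n)$ with
\begin{equation}\label{localPS}
d(x_n,T)\to0,\qquad G(x_n)\to c,\qquad\|dG(x_n)\|\to0
\end{equation}
has a convergent subsequence. Then $G$ has a critical point $x$ with $G(x)=c$. If $G\in C^2(X)$, then $x$ can be chosen with $\ind d^2G(x)\leq k$ when $\Gamma$ has dimension at most $k$, and with $\ind d^2G(x)\leq k\leq\ind^*d^2G(x)$ when $\Gamma$ is homological of degree $k$.
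\end{lem}

\begin{proof}
Since $|c-c(f)|<\delta_0$, we have
\begin{equation}\label{levels}
\{f\leq a\}\subset\{G<c-\delta_0\},\qquad\{G<c+\delta_0\}\subset f^b .
\end{equation}
The set $C$ of critical points of $G$ in $\overline T$ at level $c$ is compact. Suppose that the conclusion fails. Then $C=C^-\cup C^+$, where $\ind^*d^2G<k$ on $C^-$ and $\ind d^2G>k$ on $C^+$. Here $C^-$ is empty except in the homological case, and both sets are empty if no index bound is claimed. They are disjoint and open in $C$, hence compact.

\smallskip
\noindent{\bf Step 1.} \emph{There are an open set $U\supset C^-$ and $s>0$ such that no member of $\Gamma$ has its image in $W=\{G<c\}\cup(U\cap\{G<c+s\})$.}

If $C^-$ is empty, take $U=\emptyset$. Otherwise, each point of $C^-$ lies in the domain $O$ of a tame chart onto a product of two balls, with coordinates $(y,z)$, such that $y\in\R^d$ for some $d<k$ and $\partial_z^2G$ is uniformly coercive on $O$. Choose finitely many of these, $O_1,\dots,O_l$, and smooth functions $\omega_j:X\to[0,1]$, supported in $O_j$ and with bounded first and second derivatives, such that the interiors of the sets $\{\omega_j=1\}$ cover $C^-$. Let $U$ be the union of these interiors. Take $s\in(0,\delta_0/l)$ so small that all the functions $G_j=G-s(\omega_1+\dots+\omega_j)$, $0\leq j\leq l$, are convex in $z$ on all the $O_i$, and put $W_j=\{G_j<c\}$. By excision,
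$$
H_k(W_j,W_{j-1})\cong H_k(W_j\cap O_j,W_{j-1}\cap O_j).
$$
The two open sets on the right have convex slices $\{y=\text{const}\}$. The projection of such a set onto its image in $\R^d$ has a continuous section, by a partition of unity, and so it is a homotopy equivalence. A pair of open subsets of $\R^d$ has no homology in degree $k>d$. We conclude that $H_k(W_l,W_0)=0$.

Now $f^a\subset W_0\subset W\subset W_l\subset f^b$. If a member of $\Gamma$ had its image in $W$, then $\alpha$ would come from $H_k(W_l,f^a)$, and therefore from $H_k(W_0,f^a)$. A singular cycle representing it there would give a member of $\Gamma$ on which $G<c$, which is impossible.

\smallskip
\noindent{\bf Step 2.} \emph{Some member of $\Gamma$ has its image in $W$.}

We first fix some constants. Cover $C^+$ by balls $B(x_i,r_i)$, $1\leq i\leq m$, with the following properties. There is a tame chart onto a ball, which maps $B(x_i,3r_i)$ into the concentric ball of half the radius. In this chart there is a $(k+1)$-dimensional subspace $L_i$ such that $d^2G(w,w)\leq-2\kappa|w|^2$ at every point, for all $w\in L_i$; here $\kappa>0$ is fixed.

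Choose $\rho>0$ such that these balls cover the $2\rho$-neighborhood of $C^+$, and $U$ contains the $3\rho$-neighborhood of $C^-$. By the hypothesis on \eqref{localPS}, there is a positive $\eps<\min\{\rho/2,\delta_0,r_1,\dots,r_m\}$ such that
\begin{equation}\label{slope}
\|dG(x)\|\geq\eps\quad\text{if }d(x,T)\leq3\eps,\ |G(x)-c|\leq\eps\text{ and }d(x,C)\geq\rho .
\end{equation}
Choose $r>0$ so that, in the $i$-th chart, every segment of length $r$ starting in $B(x_i,3r_i)$ stays in the chart and has Riemannian length at most $\eps/m$. (If $C^+$ is empty, put $m=0$ and $\kappa=r=1$.) Let $2\eta=\min\{\kappa r^2,s,\eps^2/2\}$.

Take $\sigma=\sigma_n:D\to X$ with $\max G\circ\sigma<c+\eta$, and consider the closed sets
$$
S=\{\xi\in D: d(\sigma(\xi),T)\leq\eps,\ G(\sigma(\xi))\geq c-\eps\},\qquad D_0=\{f\circ\sigma\leq a\}.
$$
They are disjoint by \eqref{levels}. Since $S$ is a neighborhood of $\{G\circ\sigma\geq c\}$, we have $\sup_{D\setminus S}G\circ\sigma<c$. Fix $\eta'>0$ such that $mr\eta'$ is less than $\eta$ and less than $c-\sup_{D\setminus S}G\circ\sigma$.

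We now move $\sigma$ once in each of the $m$ charts. Let $\sigma'$ be the map obtained after $i-1$ moves; it will be within distance $\eps$ of $\sigma$. Let $\chi:D\to[0,1]$ be continuous, supported in $\sigma^{-1}(B(x_i,2r_i))\setminus D_0$, and equal to $1$ on $S\cap\sigma^{-1}(B(x_i,r_i))$. For $\xi\in\operatorname{supp}\chi$ let $g(\xi)\in L_i$ be the partial gradient of $G$ along $L_i$ at $\sigma'(\xi)$, and extend $g$ continuously to $D$. As $\dim D<\dim L_i$, there is a nowhere zero continuous map $\tilde g:D\to L_i$ with $|g-\tilde g|\leq\eta'$. The unit field $w=-\tilde g/|\tilde g|$ satisfies $\langle g,w\rangle\leq\eta'$, so Taylor's formula gives, on $\operatorname{supp}\chi$,
$$
G(\sigma'+t\chi w)\leq G(\sigma')+r\eta'-\kappa t^2\chi^2,\qquad0\leq t\leq r .
$$
The $i$-th move is the homotopy $\sigma'+t\chi w$, $0\leq t\leq r$.

After these moves we use a pseudogradient. By a partition of unity there is a locally Lipschitz vector field $\Xi$ on $X$ with $\|\Xi\|\leq1$, $dG(\Xi)\leq0$, and $dG(\Xi)\leq-\eps/2$ wherever $\|dG\|\geq\eps$. Its flow is complete because $X$ is. We let the image of $\xi$ flow for a time $\eps\chi_0(\xi)$, where $\chi_0:D\to[0,1]$ is continuous, equal to $1$ on $S$ and to $0$ on $D_0$.

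The whole homotopy is stationary on $D_0$, moves each point by at most $2\eps$, and stays in $\{G<c+2\eta\}\subset f^b$. So the final map $\tilde\sigma$ belongs to $\Gamma$. Off $S$ we have $G\circ\tilde\sigma<c$, by the choice of $\eta'$. For $\xi\in S$ there are three cases.
\begin{itemize}
\item If $d(\sigma(\xi),C^+)<2\rho$, then $\chi(\xi)=1$ in one of the moves, and hence $G(\tilde\sigma(\xi))<c+2\eta-\kappa r^2\leq c$.
\item If $d(\sigma(\xi),C^-)<2\rho$, then $\tilde\sigma(\xi)\in U\cap\{G<c+s\}$.
\item If $d(\sigma(\xi),C)\geq2\rho$, then \eqref{slope} applies along the flow line as long as $G\geq c$. Since $\eps^2/2\geq2\eta$, it follows that $G(\tilde\sigma(\xi))<c$.
\end{itemize}
Thus the image of $\tilde\sigma$ lies in $W$, which contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
We may assume that $\delta<\delta_0$. Apply Lemma \ref{tight} with $Z=X$, $e$ the identity, and $Y$ one of the spaces of Lemma \ref{confine}. Then $T$ is relatively compact, so Lemma \ref{extract} applies.
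\end{proof}

\section{Geodesics near a minimax level}

We return to $\Omega=\Omega(N,q)$; in this section $q$ is an arbitrary point of $M$. Put $H=T_qM$, and fix $r_0>0$ such that $\exp_q$ maps the ball of radius $4r_0$ diffeomorphically onto $B(q,4r_0)$, preserves distances to the center, and has a tame chart as its inverse.

As in Ekeland's work \cite{Ek}, an almost critical path is controlled by what it does at its end. We need the following form of this idea.

\begin{lem}\label{PS}
Let $E_0>0$ and $\tau\in(0,1)$ satisfy $2\tau E_0\leq r_0^2$, let $u\in C^1(M)$, and put $G(\gamma)=E(\gamma)+u(\gamma(1-\tau))$. Suppose that $\gamma_n\in\Omega$, $E(\gamma_n)\leq E_0$, $\|dG(\gamma_n)\|\to0$, and $\gamma_n(1-\tau)$ converges in $M$. Then $\gamma_n$ converges in $\Omega$.
\end{lem}

\begin{proof}
Let $P_n(t):H\to T_{\gamma_n(t)}M$ be parallel translation along $\gamma_n$ from its endpoint. Put $a_n=P_n^{-1}\gamma_n'\in L^2([0,1],H)$ and $g_n=P_n(1-\tau)^{-1}\nabla u(\gamma_n(1-\tau))$. For $V=P_nv$ with $v\in H^1_0([0,1],H)$ we have $\|V\|=\|v'\|_{L^2}$ and
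$$
dG(\gamma_n)V=\int_0^1\langle a_n+g_n\mathbf 1_{[0,1-\tau]},v'\rangle .
$$
Here $v'$ ranges over all the functions of mean zero. So there are $\xi_n\in H$ with
\begin{equation}\label{control}
a_n+g_n\mathbf 1_{[0,1-\tau]}-\xi_n\longrightarrow0\quad\text{in }L^2 .
\end{equation}

In a chart, the pair $(x,P)=(\gamma_n,P_n)$ solves the system
\begin{equation}\label{system}
x'=Pa,\qquad P'=-\mathcal C(x)(Pa,P\,\cdot\,)
\end{equation}
with $a=a_n$. Since $P$ is an isometry for the metric, it is bounded in a tame chart. There the right-hand side is linear in $a$, with coefficients which are bounded and Lipschitz in $(x,P)$. Consider two such solutions in one tame chart, whose controls $a,\tilde a$ are bounded in $L^2$. By Gronwall's inequality, their uniform distance and the $L^2$ distance of their derivatives are at most a constant times the sum of $\|a-\tilde a\|_{L^2}$ and their distance at the right end of the time interval.

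On $[1-\tau,1]$ the path $\gamma_n$ has length at most $\sqrt{2\tau E_0}\leq r_0$, and \eqref{control} gives $\tau|\xi_n|\leq r_0+o(1)$. The solution with constant control $\xi_n$ is the geodesic $\exp_q((t-1)\xi_n)$, together with its parallel translation. Both paths stay in $B(q,4r_0)$, so the two solutions are asymptotic on this interval. In particular $\exp_q^{-1}(\gamma_n(1-\tau))+\tau\xi_n\to0$, and therefore $\xi_n$ converges. It follows that $P_n(1-\tau)$ converges in norm, and so does $g_n$.

By \eqref{control}, $a_n$ now converges in $L^2[0,1]$ to a piecewise constant control. The corresponding solution of \eqref{system} ending at $q$ is a broken geodesic $\gamma$, which is defined on $[0,1]$ because $M$ is complete. Cover $\gamma$ by finitely many tame charts, and apply the above estimate in them successively, backwards from $t=1$. It shows that, for large $n$, the path $\gamma_n$ stays in these charts, and that $\gamma_n\to\gamma$ in $H^1$. Finally, $\gamma(0)\in N$ because $N$ is closed.
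\end{proof}

In Section 5 we will have to modify the energy near finitely many geodesics. This explains the set $\Sigma$ in the next statement; the basic case is $F=E$, $\Sigma=\emptyset$.

\begin{prop}\label{spot}
Let $F$ be a smooth function on $\Omega$ which equals $E$ outside a closed set $\Sigma$. Let $\Gamma$ be a minimax class for $F$ of dimension at most $k$, and put $c=c(F)$. Assume that $\|dF\|\geq\kappa$ on $\Sigma\cap\{|F-c|\leq\kappa\}$ for some $\kappa>0$. Then there are regular vectors $w_n\in\nu N$, of index at most $k$, such that:
\begin{enumerate}
\item $\exp w_n\to q$ and $|w_n|^2/2\to c$;
\item if a subsequence converges to $w$, then $\gamma_w$ is not an interior point of $\Sigma$.
\end{enumerate}
If $\Gamma$ is homological of degree $k$ and $q$ is not $k$-exceptional, the $w_n$ can be chosen of index exactly $k$.
\end{prop}

\begin{proof}
We will construct a vector $w_\tau$ for every small $\tau>0$, and then let $\tau\to0$. Put $E_0=|c|+1$, and assume that $\tau<\min\{\delta_0,\kappa/3,1/8\}$ and $2\tau E_0\leq r_0^2$.

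\smallskip
\noindent{\bf Step 1. A broken geodesic.} Multiplying $\exp_q^{-1}$ by a cutoff function, we get a smooth map $h:M\to H$, with bounded first and second covariant derivatives, which equals $\exp_q^{-1}$ on $B(q,2r_0)$. The map $e(\gamma)=h(\gamma(1-\tau))$ is Lipschitz on $\Omega$. Apply Lemma \ref{tight} to $F$, $e$ and $Y=C_b^2(H)$, with $\delta$ so small that $u=\varphi\circ h$ and its gradient and Hessian are bounded by $\tau$. We obtain a function
$$
G(\gamma)=F(\gamma)+u(\gamma(1-\tau))
$$
and a set $T$ such that $e(T)$ is relatively compact.

Let $(\gamma_n)$ be a sequence in $\Omega$ satisfying \eqref{localPS}, at the level $c(G)$. For large $n$ we have $|F(\gamma_n)-c|<3\tau$ and $\|dF(\gamma_n)\|<3\tau$. Hence $\gamma_n\notin\Sigma$, so that $F=E$ near $\gamma_n$ and $E(\gamma_n)\leq E_0$. It follows that $d(\gamma_n(1-\tau),q)\leq r_0$ and $\gamma_n(1-\tau)=\exp_qe(\gamma_n)$. Since $d(e(\gamma_n),e(T))\to0$, these points converge along a subsequence, and then so do the paths $\gamma_n$, by Lemma \ref{PS}.

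Lemma \ref{extract} now yields a critical point $x_\tau$ of $G$ at the level $c(G)$, whose Hessian $Q$ satisfies $\ind Q\leq k$, and also $\ind^*Q\geq k$ in the homological case. As before, $x_\tau\notin\Sigma$, and $|E(x_\tau)-c|\leq2\tau$. By the first variation formula, $x_\tau$ coincides on $[0,1-\tau]$ with $\gamma_v$ for some $v=v_\tau\in\nu N$, it is a geodesic on $[1-\tau,1]$, and its velocity jumps by $\nabla u$ at $1-\tau$. The two speeds differ by at most $\tau$. Consequently, as $\tau\to0$, they remain bounded, and
\begin{equation}\label{near}
|v_\tau|^2/2\to c,\qquad\sup_{|t-1|\leq5\tau}d(\gamma_{v_\tau}(t),q)\to0 .
\end{equation}

\smallskip
\noindent{\bf Step 2. Its index.} We claim that, for small $\tau$,
\begin{equation}\label{compare}
i((1-\tau)v)\leq\ind Q,\qquad\ind^*Q\leq i^*((1+3\tau)v).
\end{equation}
Let $V\in T_{x_\tau}\Omega$, and put $z=V(1-\tau)$ and $J=\int_{1-\tau}^1|\nabla V|^2$, so that $|V|^2\leq\tau J$ on $[1-\tau,1]$. The second variation formula gives
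$$
Q(V)=I_0(V)+\nabla^2u(z,z)+J-\int_{1-\tau}^1\langle R(V,x_\tau')x_\tau',V\rangle ,
$$
where $I_0$ is the index form of $\gamma_v$ over $[0,1-\tau]$, including the term at $t=0$. (The terms containing the acceleration of the variation at $1-\tau$ cancel, because of the jump condition.) Restricting $Q$ to the fields that vanish on $[1-\tau,1]$, we get the first inequality.

For the second one, let $\tilde I$ be the index form of $\gamma_v$ over $[0,1+3\tau]$. Let $\tilde V$ be the field along this geodesic which equals $V$ on $[0,1-\tau]$ and then decreases linearly, in a parallel frame, from $z$ to $0$. Near $q$ the curvature is bounded. So, for small $\tau$, the curvature terms over $[1-\tau,1]$ and over $[1-\tau,1+3\tau]$ are $O(\tau^2)J$, and the term $\nabla^2u(z,z)$ is at most $\tau^2J$ in absolute value. Since $\int_{1-\tau}^{1+3\tau}|\nabla\tilde V|^2=|z|^2/(4\tau)\leq J/4$, we obtain
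$$
Q(V)\geq\tilde I(\tilde V)+J/2
$$
when $\tau$ is small. Thus, if $\tilde I$ is coercive on a closed subspace, $Q$ is coercive on its preimage under the bounded linear map $V\mapsto\tilde V$. The codimension of this preimage is no larger, which proves \eqref{compare}.

\smallskip
\noindent{\bf Step 3. A regular vector.} Since $i((1-\tau)v)\leq k$, Lemma \ref{shorten} provides $s\in(1-2\tau,1-\tau)$ such that $w_\tau=sv$ is regular of index at most $k$.

If $\Gamma$ is homological and $q$ is not $k$-exceptional we choose $w_\tau$ differently. By \eqref{compare} and Lemma \ref{shorten}, the inequalities $i^*((1-2\tau)v')\leq k\leq i((1+4\tau)v')$ hold for $v'=v$, and hence for all $v'$ near $v$. For these vectors,
$$
t_{k+1}(v')\geq1-2\tau,\qquad t_k(v')\leq1+4\tau .
$$
If $t_k=t_{k+1}$ on a neighborhood of $v$, then $t_k(v)v\in\mathcal Z_k$ and $|t_k(v)-1|\leq4\tau$. In view of \eqref{near}, this cannot happen for arbitrarily small $\tau$. So, for small $\tau$, there are vectors $v'$ as close to $v$ as we wish with $t_k(v')<t_{k+1}(v')$. Take one which is within $\tau$ of $v$, for a fixed distance on $\nu N$, and such that $|v'|$ is within $\tau$ of $|v|$ and $\gamma_{v'}$ is within $\tau$ of $\gamma_v$ on $[0,2]$. The interval $(t_k(v'),t_{k+1}(v'))$ contains some $s$ with $|s-1|\leq5\tau$. By \eqref{between}, $w_\tau=sv'$ is regular of index $k$.

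In both cases (1) follows from \eqref{near}. If $w_\tau\to w$ along a sequence $\tau\to0$, then $v_\tau\to w$ as well, so $\gamma_{v_\tau}\to\gamma_w$ in $C^1$. The path $x_\tau$ differs from $\gamma_{v_\tau}$ only on $[1-\tau,1]$, where both have bounded speed. Therefore $x_\tau\to\gamma_w$ in $\Omega$, and (2) holds because $x_\tau\notin\Sigma$.
\end{proof}

\section{Morse theory for a generic endpoint}

\noindent{\bf Generic points}

For $j\geq0$ and rational $b$, let $n_{j,b}(q)\in\{0,1,\dots,\infty\}$ be the number of regular vectors $v\in\nu N$ of index $j$ with $\exp v=q$ and $|v|^2/2<b$. Since regular vectors persist, the sets $\{n_{j,b}>m\}$, $m=0,1,\dots$, are open in $M$.

\begin{defn}
A point $q$ is \emph{generic} if each function $n_{j,b}$ is either infinite at $q$ or constant near $q$.
\end{defn}

A point which is not generic lies on the boundary of one of the countably many open sets above. Hence the generic points form a residual set, and this is the set for which we will prove Theorem \ref{main}. Their usefulness comes from the following compactness property.

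\begin{lem}\label{compact}
Let $q$ be generic, with $n_{j,b}(q)<\infty$. Let $w_n$ be regular vectors of index $j$ such that $\exp w_n\to q$ and $|w_n|^2/2<b$. Then a subsequence converges to one of the vectors counted by $n_{j,b}(q)$.
\end{lem}

\begin{proof}
The $n_{j,b}(q)$ vectors in question persist, and give as many distinct vectors counted by $n_{j,b}(q')$ for each $q'$ near $q$. As $n_{j,b}(q')=n_{j,b}(q)$, there are no others. So infinitely many $w_n$ lie on one of these continuous branches.
\end{proof}

\medskip
\noindent{\bf Crossing a level}

If $\gamma$ is a regular geodesic of index $j$ and energy $c$, the Morse-Palais lemma \cite{Pa1} gives a chart of $\Omega$ centered at $\gamma$ in which
$$
E=c-|y|^2+|z|^2,\qquad y\in\R^j .
$$
We fix such a chart, tame, for each $\gamma$. For small $\eps$ we let $\Delta_\gamma(\eps)$ be the disk $\{z=0,\ |y|^2\leq2\eps\}$.

Let $q$ be generic and $b$ rational. We treat two situations at the same time.
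\begin{enumerate}
\item[(A)] $\G$ is the set of regular geodesics of index at most $k$ in $\Omega^b$. A pair of spaces is called \emph{trivial} if it is $k$-connected.
\item[(B)] The point $q$ is not $k$-exceptional, and $\G$ is the set of regular geodesics of index $k$ in $\Omega^b$. A pair is called \emph{trivial} if its homology vanishes in degree $k$.
\end{enumerate}

\begin{lem}\label{cross}
In either situation, assume that $\G$ is finite.
\begin{enumerate}
\item If $a<a'<b$ and no member of $\G$ has its energy in $[a,a']$, then $(\Omega^{a'},\Omega^a)$ is trivial.
\item Let $\gamma_1,\dots,\gamma_m$ be the members of $\G$ with a given energy $c<b$. For all small $\eps>0$ there is an open set $\Theta\subset\Omega^{c+\eps}$, containing $\Omega^{c-\eps}$ and the disks $\Delta_{\gamma_i}(\eps)$, such that $(\Omega^{c+\eps},\Theta)$ is trivial. Moreover, if these disks are attached to $\Omega^{c-\eps}$ along their boundaries, the natural map from the resulting space to $\Theta$ is a weak homotopy equivalence.
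\end{enumerate}
\end{lem}

\begin{proof}
For (1) put $F=E$ and $\Sigma=\emptyset$. For (2) we lower the critical points as in \cite[\S3]{Mi}. Put $a=c-\eps$ and $a'=c+\eps$. We take $\eps$ so small that $a'<b$, no other member of $\G$ has its energy in $[a,a']$, and the sets $O_i=\{|y|^2<3\eps,\ |z|^2<3\eps\}$ have disjoint closures contained in the charts of the $\gamma_i$. Choose a smooth function $\mu$ with $\mu(0)>\eps$, $\mu=0$ on $[2\eps,\infty)$ and $-3/4\leq\mu'\leq0$. Define
$$
F=E-\mu(|y|^2+2|z|^2)\quad\text{on each }O_i,\qquad F=E\quad\text{elsewhere},
$$
and let $\Sigma$ be the union of the sets $\{|y|^2+2|z|^2\leq2\eps\}$. Then $F^{a'}=\Omega^{a'}$. In coordinates, the gradient of $F$ has norm at least $|(y,z)|/2$, and $F(\gamma_i)<a$. So $\|dF\|\geq\kappa$ on $\Sigma\cap\{F\geq a-\kappa\}$ for some $\kappa>0$.

Put $\Theta=F^a$. It is the union of the open sets $\Omega^a$ and $\Theta\cap O_i$. On $O_i$ we have $F(y,0)\leq c-\mu(0)<a$, and both $E$ and $F$ increase with $|z|$. Shrinking $z$ to $0$ therefore deforms the pair $(\Theta\cap O_i,\Omega^a\cap O_i)$ onto the pair $(\{|y|^2<3\eps\},\{\eps<|y|^2<3\eps\})$, which is equivalent to $(\Delta_{\gamma_i}(\eps),\partial\Delta_{\gamma_i}(\eps))$. By gluing, this gives the last assertion of (2).

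In both (1) and (2) it remains to see that $(F^{a'},F^a)$ is trivial. Suppose that it is not. In situation (A) there is a map from a disk of dimension at most $k$ to $F^{a'}$, with boundary in $F^a$, which cannot be deformed into $F^a$ with its boundary fixed. By compactness the boundary lies in $F^{a''}$ for some $a''<a$. Let $\Gamma$ be the homotopy class of this map in $F^{a'}$, relative to the boundary. In situation (B), a nonzero element of $H_k(F^{a'},F^a)$ comes from some $\alpha\in H_k(F^{a'},F^{a''})$ with $a''<a$, and we let $\Gamma$ be the homological class defined by $\alpha$.

Either way, no member of $\Gamma$ has its image in $F^a$. So $a''<a\leq c(F)<a'$, and $\Gamma$ is a minimax class for $F$. Let $w_n$ be the vectors given by Proposition \ref{spot}. By Lemma \ref{compact}, a subsequence converges to a vector $w$ such that $\gamma_w\in\G$, and $E(\gamma_w)=c(F)\in[a,a']$. In (1) there is no such geodesic. In (2) it must be one of the $\gamma_i$, which are interior points of $\Sigma$, and this contradicts Proposition \ref{spot}.
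\end{proof}

\medskip
\noindent{\bf Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q$ be generic. We begin with (2). Its hypothesis allows us to use Lemma \ref{cross}, in situation (A), with any $j\leq k$ in place of $k$ and any rational number less than $b$ in place of $b$.

We construct by induction CW complexes $\emptyset=\K_{-1}\subset\K_0\subset\dots\subset\K_k$ and compatible maps $g:\K_j\to\Omega^b$. The complex $\K_j$ is obtained from $\K_{j-1}$ by adding one $j$-cell for each regular geodesic $\gamma\in\Omega^b$ of index $j$. The cells whose geodesics have energy less than $t$ will form a subcomplex $\K_j^t$, and we will have that
\begin{equation}\label{induction}
g:\K_j^t\to\Omega^t\text{ is $j$-connected for every }t\leq b .
\end{equation}

Suppose this has been done for $j-1$. Let $\gamma$ have index $j$ and energy $c$, and choose a disk $\Delta_\gamma(\eps_\gamma)$. By \eqref{induction} for $j-1$, its boundary is homotopic in $\Omega^c$ to the image under $g$ of a map $S^{j-1}\to\K_{j-1}^c$. We attach the cell of $\gamma$ by this map. We define $g$ by the homotopy on a collar of the boundary of the cell, and by the disk $\Delta_\gamma(\eps_\gamma)$ on the rest. (For $j=0$ the cell is a point, and it is sent to $\gamma$.)

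Let us check \eqref{induction}. The energies of the cells of $\K_j$, which we call the levels, have no accumulation point below $b$. For $t<0$ both spaces are empty. Suppose that \eqref{induction} holds for some $t<b$ which is not a level, and let $c$ be the next level, or $b$ if there is none. By Lemma \ref{cross}(1) it holds on $[t,c)$. It also holds at $c$, because every compact subset of $\Omega^c$ lies in some $\Omega^{t'}$ with $t'<c$.

To cross a level $c$, take $\eps$ small enough for Lemma \ref{cross}(2), smaller than the numbers $\eps_\gamma$ of this level, and such that $g$ maps the corresponding collars into $\Omega^{c-\eps}$. Then $g$ factors as
$$
\K_j^{c+\eps}=\K_j^{c-\eps}\cup\text{cells}\longrightarrow\Omega^{c-\eps}\cup\text{cells}\longrightarrow\Theta\longrightarrow\Omega^{c+\eps}.
$$
The first map is $j$-connected, since it results from attaching the same cells to both sides of a $j$-connected map. The second is a weak equivalence, because on each cell it consists of the disk $\Delta_\gamma(\eps)$ and a homotopy of its boundary within $\Omega^{c-\eps}$. The third is $j$-connected by Lemma \ref{cross}(2). This proves \eqref{induction}, and with it the first part of (2).

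If the hypothesis holds for all $k$, then $g:\bigcup_j\K_j\to\Omega^b$ is a weak homotopy equivalence. It is a homotopy equivalence because metrizable Hilbert manifolds have the homotopy type of CW complexes \cite{Pa2}.

In (1) there is nothing to prove if the left-hand side is infinite. If it is finite, then (2) applies. The map $g$ is onto in homology up to degree $k$, so $\beta_j\leq m_j$ for all $j\leq k$.

For (3) we may assume that $m_k<\infty$, and we use Lemma \ref{cross} in situation (B). It gives $H_k(\Omega^{a'},\Omega^a)=0$ when $[a,a']$ contains no energy of a regular geodesic of index $k$, and $\dim H_k(\Omega^{c+\eps},\Omega^{c-\eps})\leq m$ when there are $m$ such geodesics of energy $c$. By the exact sequences of triples, $\dim H_k(\Omega^t)\leq m_k$ for all but finitely many $t<b$. Since $H_k(\Omega^b)$ is the direct limit of these spaces, $\beta_k\leq m_k$.
\end{proof}

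\begin{proof}[Proof of Corollary \ref{serre}]
Take $N=\{p\}$, and regard the $n_{j,b}$ as functions of $(p,q)$. The sets $\{n_{j,b}>m\}$ are open in $M\times M$. Hence, for a residual set of pairs, $q$ is generic with respect to $\{p\}$. Since $\Omega$ is equivalent to the loop space of $M$, the first two assertions follow from parts (1) and (2) of Theorem \ref{main}.

The last one is Serre's argument \cite{Se}. Suppose that $M$ is equivalent to a finite-dimensional complex, and $\Omega$ to a finite one. Then $\pi_1(M)$ is finite. Over any field, the homology of the universal cover $\tilde M$ has a top degree $n$, and that of its loop space has a top degree $d$. In the spectral sequence of the path fibration the nonzero term $E^2_{n,d}$ survives, which forces $n=d=0$. So $\tilde M$ is acyclic over every field, and therefore contractible. A nontrivial finite group has no finite-dimensional classifying space, and we conclude that $M$ is contractible.
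\end{proof}

\begin{proof}[Proof of Corollary \ref{normals}]
In this case $\Omega$ is diffeomorphic to $N\times H^1_0([0,1],H)$, and the critical points of $E$ are the segments from $N$ to $q$ which are orthogonal to $N$. Apply Theorem \ref{main}(1) with $b=\infty$.
\end{proof}

\begin{rem}
Under the hypothesis of Theorem \ref{main}(2), every geodesic $\gamma_v\in\Omega^b$ of index at most $k$ is regular. To see this, apply Lemma \ref{compact} to the regular vectors $sv$, $s\uparrow1$, given by Lemma \ref{shorten}. If moreover $m_0,\dots,m_k$ are finite, the Euler characteristic of $\K_k$ yields the strong Morse inequality
$$
m_k-m_{k-1}+\dots\pm m_0\geq\beta_k-\beta_{k-1}+\dots\pm\beta_0 .
$$
\end{rem}

\begin{rem}
Atkin's example \cite{At} shows that Theorem \ref{main} cannot hold for every $q$. Note also that a generic choice of $q$ does not restore the Palais-Smale condition. If $N$ is an orthonormal sequence in a Hilbert space, the segments from $N$ to $q$ violate it for every $q$. Finally, the inequalities are sharp. In the unit sphere of $\ell_2$ all geodesics longer than $\pi$ have infinite index. So two generic points are joined by exactly one regular geodesic in this sphere, which is contractible, and by exactly two in its antipodal quotient, whose loop space has two contractible components.
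\end{rem}

By parts (2) and (3) of Theorem \ref{main}, the inequality $m_k\geq\beta_k$ can fail at a generic point only if this point is $k$-exceptional and, in addition, is the end of infinitely many regular geodesics of bounded length and index less than $k$. We have not been able to exclude this possibility.

\begin{op}
Can the exception in Theorem \ref{main}(3), or even the finiteness hypothesis in Theorem \ref{main}(2), be removed?
\end{op}

\end{document}
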